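\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Om}{\Omega}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\spc}{\mathrm{spin}^c}

\begin{document}

\title{Scalar curvature of small exotic $\R^4$'s and punctured $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are open subsets of $\R^4$, homeomorphic to $\R^4$, which carry no complete metric of uniformly positive scalar curvature. Nor do they carry a complete metric of non-negative scalar curvature which has finite volume or satisfies a Sobolev inequality. We prove a similar result for punctured $4$--manifolds with non-zero Seiberg--Witten invariant. The geometric input is a criterion, with sharp exponent, for a complete $4$--manifold to be exhausted by domains whose boundaries admit positive scalar curvature.
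\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the influence of the smooth structure of an open $4$--manifold on the scalar curvature $s$ of its complete metrics. If $s\ge1$ then Gromov's $\mu$--bubbles \cite{Gr,CL} exhaust the manifold by compact domains whose boundaries admit positive scalar curvature, and gauge theory can be applied to these domains. In this way Chodosh--M\'aximo--Mukherjee \cite{CMM} found uncountably many exotic $\R^4$'s with no complete metric satisfying $s\ge1$. S Chen \cite{Ch} excluded such metrics on punctured blow-ups of homotopy K3 surfaces. Exhaustions of the same kind are known when $s$ decays quadratically with a large enough constant (Wang--Zhu \cite{WZ}), and for contractible manifolds with $\Ric\ge0$ and Euclidean volume growth (An--Yoon \cite{AY}).

We go further in two directions. The first concerns \emph{small} exotic $\R^4$'s, by which we mean those that embed smoothly in the standard $\R^4$. These have incomplete metrics of constant curvature $1$, so no obstruction can come from a compact subset by itself. As far as we know, none of them had been shown to lack a complete metric with $s\ge1$. Secondly, we replace the positive lower bound on $s$ by an integrability condition on the conformal Laplacian. This condition allows scalar-flat metrics and involves no bound on the curvature or the injectivity radius.

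Throughout, $4$--manifolds are smooth, connected and oriented, and a \emph{domain} is a compact codimension~$0$ submanifold.

\subsection{Non-existence results}

We consider complete metrics of the following three types.
\begin{enumerate}
\item[(M1)] $s\ge0$, and there are $q\in[2,10)$ and $C<\infty$ such that
\begin{equation}\label{sobolev}
\|u\|_{L^q}^2\le C\int\left(|\nabla u|^2+su^2\right)
\end{equation}
for all compactly supported $u$.
\item[(M2)] $s\ge0$, $s\not\equiv0$, and the volume is finite.
\item[(M3)] $\Ric\ge0$, and there are $c>0$ and $\nu>5/2$ such that the balls about some point satisfy $\Vol B_r\ge cr^\nu$ for $r\ge1$.
\end{enumerate}
With $q=2$, type (M1) contains all metrics with $s\ge1$, and all metrics with $s\ge0$ whose Laplacian has a spectral gap. With $q=4$ it contains all metrics with $s\ge0$ and positive Yamabe constant. Among these are the complete gradient shrinking Ricci solitons \cite{BLC,LW}.

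\begin{thm}\label{thm:small}
There exist an open subset $R\subset\R^4$ homeomorphic to $\R^4$ and a compact set $K\subset R$ such that the following hold for every connected open set $U$ with $K\subset U\subset R$.
\begin{enumerate}
\item[\rm(i)] $U$ has no complete metric of type (M1), (M2) or (M3). More generally, it has no metric satisfying Condition~(A) below.
\item[\rm(ii)] If $U$ has a metric with $s\ge12$ in which the closed $d$--neighbourhood of $K$ is compact, then $d\le\pi/2$.
\end{enumerate}
\end{thm}

For $R$ one can take the exotic $\R^4$ associated to any h-cobordism between closed, simply connected $4$--manifolds with $b^+\ge2$ whose Seiberg--Witten invariants do not correspond up to sign. For suitable h-cobordisms the sets $U$ include uncountably many non-diffeomorphic exotic $\R^4$'s, by the work of De~Michelis--Freedman \cite{DF} (see also \cite[Section~9.4]{GS}).

\begin{cor}\label{cor:open}
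Every non-empty connected open subset of $\R^4$ is homeomorphic to an open subset of $\R^4$ with no complete metric of type (M1), (M2) or (M3).
\end{cor}

Our second result restricts the intersection form.

\begin{thm}\label{thm:bplus}
Let $X$ be a closed $4$--manifold with $b^+(X)\ge2$ and a non-zero Seiberg--Witten invariant. Let $M$ be a non-compact $4$--manifold with a complete metric of type (M1), (M2) or (M3). If every domain in $M$ has an orientation preserving embedding in $X$, then $b^+(M)=0$.
\end{thm}

Thus $X\setminus\{\text{point}\}$ has no complete metric of these types. This applies, for example, to every compact K\"ahler surface with $p_g>0$. Another consequence is that a smooth non-compact shrinking soliton which arises as a blow-up limit of a Ricci flow on $X$ has negative semi-definite intersection form.

\subsection{Exhaustions}

Let $(M,g)$ be a complete, non-compact Riemannian $4$--manifold and
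\[L=-6\Delta+s\]
its conformal Laplacian, where $\Delta=\operatorname{div}\nabla$. Both theorems depend on one of the following conditions.
\begin{enumerate}
\item[(A)] Outside some compact set, $s\ge0$ and there is a smooth function $v>0$ with $Lv\ge0$ and $v\in L^5$.
\item[(A$'$)] On all of $M$, $s\ge0$ and there is a smooth function $v>0$ with $Lv\ge0$, $Lv\not\equiv0$ and $v\in L^5$.
\end{enumerate}
Completeness is part of both conditions. Each of (M1), (M2), (M3) implies (A$'$), see Proposition~\ref{prop:examples}.

\begin{thm}\label{thm:cut}
If (A) holds then every compact subset of $M$ lies in the interior of a connected domain $\Om$ whose boundary admits a metric of positive scalar curvature. If (A$'$) holds then we can arrange that $\Om$ admits a metric of positive scalar curvature which is a product near $\partial\Om$.
\end{thm}

The exponent $5$ cannot be increased. To see this, give $T^2\times\R^2$ a metric which over the end $[1,\infty)\times T^3$ has the form $dr^2+r\,g_0$ with $g_0$ flat. Over the end $s=0$, and $v=r^{-1/2}$ is a harmonic function which lies in $L^p$ for every $p>5$. However, the boundary of any large domain has a component which maps to $T^3$ with non-zero degree, and this component does not admit positive scalar curvature \cite{SY,GL}. For related examples see Lott \cite{Lo}.

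This example marks the limit of our method. We do not prove Theorem~\ref{thm:small}~(i) or Theorem~\ref{thm:bplus} for arbitrary complete metrics with $s>0$. In particular, we leave open whether a punctured K3 surface carries such a metric.

\subsection{Outline}

In Section~\ref{sec:conformal} we use (A) to find complete conformal metrics in which the end has cross-sections of arbitrarily small area. In Section~\ref{sec:bubbles} these cross-sections take the place of the inner barrier in the $\mu$--bubble construction, and Theorem~\ref{thm:cut} follows. Section~\ref{sec:monopoles} contains the gauge theory. The remaining results are proved in Section~\ref{sec:proofs}.

\section{Conformal changes}\label{sec:conformal}

\subsection{Positive supersolutions}

Let $\psi\ge0$ be a smooth, compactly supported function with $s+\psi\ge0$. Set $L_\psi=L+\psi$ and
\[Q(u)=\int_M\left(6|\nabla u|^2+(s+\psi)u^2\right).\]
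Fix an exhaustion $D_1\subset D_2\subset\cdots$ of $M$ by connected domains. Given a smooth integrable function $\phi\ge0$, $\phi\not\equiv0$, let $u_k$ be the solution to
\[L_\psi u_k=\phi\ \text{ in }D_k,\qquad u_k=0\ \text{ on }\partial D_k,\]
extended by zero. By the maximum principle, $0\le u_k\le u_{k+1}$. Multiplying the equation by $\min(u_k,\tau)$ and integrating gives
\begin{equation}\label{trunc}
Q(\min(u_k,\tau))\le\tau\int_M\phi,\qquad\tau>0.
\end{equation}
If the $u_k$ are locally bounded then they converge smoothly over compact sets to a positive solution of $L_\psi u=\phi$, which we denote by $G_\phi$.

Call $Q$ \emph{coercive} if for every domain $D$ there is a constant $C$ such that $\|u\|^2_{L^2(D)}\le CQ(u)$ for all compactly supported $u$ on $M$. If $Q$ is coercive and $\phi$ has compact support then $G_\phi$ exists, because the identity $Q(u_k)=\int\phi u_k$ gives a bound on $Q(u_k)$.

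\begin{prop}\label{prop:examples}
A complete metric of type (M1), (M2) or (M3) satisfies (A$'$).
\end{prop}

\begin{proof}
For (M2) take $v=1$.

For (M1) take $\psi=0$. Then $Q$ is coercive, and we set $v=G_\phi$ for some compactly supported $\phi$. Each $u_k$ attains its maximum on the support of $\phi$, so $v$ is bounded. By \eqref{sobolev} and \eqref{trunc},
\[\Vol\{v>\tau\}\le C\tau^{-q/2}.\]
Since $q/2<5$, it follows that $v\in L^5$.

For (M3) set $V_j=\Vol B_{2^j}$. By Li--Yau \cite{LY} the Laplacian has a positive Green's function, which at distance $r$ from the pole is at most $C\int_r^\infty t\,(\Vol B_t)^{-1}dt$. Let $v$ be the potential of a non-negative, non-zero, smooth function of compact support. Then $Lv\ge0$ and $Lv\not\equiv0$. Volume doubling and the monotonicity of $V_j$ give
\[\int_{B_{2^{k+1}}\setminus B_{2^k}}v^5
\le CV_k\Big(\sum_{j\ge k}4^jV_j^{-1}\Big)^5
\le C\Big(\sum_{j\ge k}4^jV_j^{-4/5}\Big)^5
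\le C'\,2^{k(10-4\nu)}\]
for large $k$. This is summable because $\nu>5/2$.
\end{proof}

\begin{lemma}\label{lemma:G}
If (A) holds then there exist $\psi$ as above, a smooth function $G>0$ on $M$, and a constant $C$ such that
\[L_\psi G>0,\qquad G\in L^5,\qquad
\int_{\{G<\tau\}}|\nabla G|^2\le C\tau\quad\text{for all }\tau>0.\]
If (A$'$) holds then we can take $\psi=0$.
\end{lemma}

\begin{proof}
After enlarging the compact set in (A) we can extend $v$ to a smooth positive function on $M$. Choose $\psi$ so that $s+\psi\ge0$, $L_\psi v\ge0$ and $L_\psi v\not\equiv0$. Under (A$'$) take $\psi=0$. The identity
\[Q(u)=\int_M\Big(6v^2\,|\nabla(u/v)|^2+\frac{L_\psi v}{v}\,u^2\Big)\]
and the Poincar\'e inequality show that $Q$ is coercive.

Let $\{\phi_i\}$ be a locally finite partition of unity by non-zero functions of compact support. The maximum principle, applied to the approximating solutions outside the support of $\phi_i$, gives $G_{\phi_i}\le C_iv$ for some constant $C_i$. Choose $c_i>0$ so small that $\sum c_iC_i\le1$ and $\phi=\sum c_i\phi_i$ is integrable. The approximating solutions for $\phi$ are then bounded by $v$. Hence $G=G_\phi$ exists and lies in $L^5$. The gradient estimate follows from \eqref{trunc} and Fatou's lemma.
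\end{proof}

\subsection{Small cross-sections}

Let $G$ be as in Lemma~\ref{lemma:G}, and for $0\le t\le1$ set
\[g_t=(G+t)^2g.\]
This metric is complete when $t>0$. Its scalar curvature is $(G+t)^{-3}(LG+ts)$, which is positive outside the support of $\psi$.

\begin{lemma}\label{lemma:small}
Given a compact set $K'\subset M$ and $a>0$, there exist $t\in(0,1]$ and a domain $\Om_0\supset K'$ whose boundary has $g_t$--area less than $a$.
\end{lemma}

\begin{proof}
Let $t$ be so small that $G\ge2t$ on $K'$. Let $\eta\colon\R\to[0,1]$ be a smooth function which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Since $g$ is complete, for any $\epsilon>0$ there is a smooth, compactly supported $\zeta\colon M\to[0,1]$ with $\zeta=1$ on $K'$ and $|\nabla\zeta|\le\epsilon$. Set $f=\zeta\cdot\eta(G/t)$.

Expressed in terms of $g$, the total variation of $f$ with respect to $g_t$ is
\[\int_M(G+t)^3|\nabla f|
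\le Ct^2\int_{\{t<G<2t\}}|\nabla G|+8\epsilon\int_{\{G>t\}}G^3.\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lemma:G}, the first term on the right is at most
\[C'\big(t^5\Vol\{t<G<2t\}\big)^{1/2}
\le C'\Big(\int_{\{G<2t\}}G^5\Big)^{1/2},\]
which tends to $0$ with $t$. The second term is at most $8\epsilon t^{-2}\int G^5$. Choosing first $t$ and then $\epsilon$ we can make the total variation less than $a$. By the coarea formula and Sard's theorem, some superlevel set of $f$ has the required properties.
\end{proof}

\section{Prescribed mean curvature}\label{sec:bubbles}

\subsection{The functional}

We recall some facts about $\mu$--bubbles from \cite{Gr,CL,Zh}. Given a smooth function $h$ on a Riemannian $4$--manifold, set
\[\mathcal A(\Om)=\Per(\Om)+\int_\Om h\]
for sets $\Om$ of finite perimeter. If $\Om$ minimizes $\mathcal A$ under compactly supported variations then $Y=\partial\Om$ is smooth, and its mean curvature with respect to the outward normal is $H=-h$. When $Y$ is compact, the second variation formula and the Gauss equation give
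\begin{equation}\label{stab}
\int_Y\big(2|\nabla u|^2+s_Yu^2\big)\ge
\int_Y\Big(s+\frac43h^2-2|\nabla h|\Big)u^2
\end{equation}
for all functions $u$ on $Y$. If the bracket on the right is positive then so is the conformal Laplacian $-8\Delta_Y+s_Y$. In that case the induced metric on $Y$ is conformal to one of positive scalar curvature.

A compact smooth hypersurface along which $h\to+\infty$ is an outer barrier for the minimization problem, and one along which $h\to-\infty$ is an inner barrier.

\subsection{Proof of Theorem~\ref{thm:cut}}

Let $K$ be a connected domain whose interior contains the given compact set and the support of $\psi$. Let $K'$ be a domain containing $K$ in its interior.

Consider a set containing $K$ which minimizes $g_t$--perimeter among such sets, under variations supported in $K'$. Because $\partial K$ is smooth, this set is almost minimizing near $\partial K$, and it obeys the lower density estimate for the perimeter \cite[Chapter~21]{Ma}. The constants are uniform in $t$, since the $g_t$ with $0\le t\le1$ form a compact family of metrics on $K'$. Hence there is an $a>0$, independent of $t$, with the following property:
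\begin{equation}\label{density}
\text{if the boundary of such a set meets $K$, its perimeter is at least $a$.}
\end{equation}
Choose $t$ and $\Om_0$ by Lemma~\ref{lemma:small}. For the rest of the proof all quantities refer to $g_t$.

By completeness there is a smooth proper function $\rho\colon M\to[0,\infty)$ with $|\nabla\rho|\le1$ which vanishes on $\Om_0$. Let $\theta\colon[0,\infty)\to[0,1]$ be a smooth function which vanishes near $0$ and equals $1$ on $[1,\infty)$. For a large regular value $D$ of $\rho$ define
\[h=\frac{4\,\theta(\rho)}{D-\rho}\qquad\text{on }\{\rho<D\}.\]
Where $\rho\ge1$ we have $2|\nabla h|\le h^2/2$. On the compact set $\{\rho\le1\}\setminus\operatorname{int}K$ we have $s>0$ and $|\nabla h|=O(1/D)$. Therefore, if $D$ is sufficiently large,
\begin{equation}\label{hineq}
2|\nabla h|\le\tfrac12(h^2+s)\qquad\text{outside }K.
\end{equation}

Let $\Om$ minimize $\mathcal A$ among the sets with $K\subset\Om\Subset\{\rho<D\}$. A minimizer exists because $\{\rho=D\}$ is an outer barrier. Since $h\ge0$ and $h=0$ on $\Om_0$,
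\[\Per(\Om)\le\mathcal A(\Om)\le\mathcal A(\Om_0)<a.\]
By \eqref{density}, $Y=\partial\Om$ is disjoint from $K$, so $\Om$ is an unconstrained local minimizer. It is connected, because discarding a component disjoint from $K$ would decrease $\mathcal A$. By \eqref{stab} and \eqref{hineq} the induced conformal class on $Y$ contains a metric of positive scalar curvature. This proves the first assertion.

Now assume (A$'$). Then $s>0$ and \eqref{hineq} hold throughout $\Om$. Let $f\ge0$ be a smooth function on $\Om$ which vanishes on $K$. For $\tau>0$ the set $\Om\cap\{f\le\tau\}$ contains $K$. Comparing it with $\Om$ we find, for almost every $\tau$,
\[\Area(Y\cap\{f>\tau\})+\int_{\Om\cap\{f>\tau\}}h\le\Area(\Om\cap\{f=\tau\}).\]
Integration over $\tau$ yields
\[\int_Yf\le\int_\Om\big(|\nabla f|-hf\big).\]
Take $f=hu^2$. Using \eqref{hineq} and $4h|u||\nabla u|\le\frac32h^2u^2+\frac83|\nabla u|^2$ we obtain
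\[2\int_Yhu^2\le\int_\Om\Big(\frac83|\nabla u|^2+\frac12su^2\Big).\]
Since $H=-h$, this gives
\[\int_\Om\big(6|\nabla u|^2+su^2\big)+2\int_YHu^2
\ge\int_\Om\Big(3|\nabla u|^2+\frac12su^2\Big).\]
A conformal change by the first eigenfunction of the quadratic form on the left therefore produces a metric on $\Om$ with positive scalar curvature and minimal boundary.

Akutagawa--Botvinnik \cite{AB} proved that if a compact manifold has such a metric, and the induced conformal class on its boundary contains a metric of positive scalar curvature, then it has a metric of positive scalar curvature which is a product near the boundary. This completes the proof.\qed

\section{Monopoles}\label{sec:monopoles}

\subsection{A vanishing result}

In the next proof we choose a perturbation by pairing with a self-dual harmonic form, and then stretch a neck of positive scalar curvature. This scheme is used by Fr\o yshov in the proof of \cite[Theorem~1.2]{Fr}, where the cross-sections are rational homology spheres. In our situation $b_1(\partial\Om)$ may be positive, and we argue by a direct estimate.

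\begin{prop}\label{prop:vanish}
Let $X$ be a closed $\spc$ $4$--manifold and $\Om\subset X$ a domain with $b^+(\Om)>0$. Suppose $\Om$ has a metric of positive scalar curvature which is a product near $Y=\partial\Om$. Then for some metric and perturbation the Seiberg--Witten equations over $X$ have no solution.
\end{prop}

\begin{proof}
Extend the metric over $X$ so that it is a product near $Y$, and let $X_T$ be the result of inserting a neck $[0,T]\times Y$. Let $r$ be the coordinate along the neck, with $r=0$ on $\partial\Om$.

Since $b^+(\Om)>0$ there is a non-zero closed, self-dual $L^2$ form $\omega$ on $\Om\cup[0,\infty)\times Y$. Over the end $\omega=db$, where $b$ decays exponentially together with its derivatives \cite{APS}. Cutting off $b$ over $T/2\le r\le T/2+1$ we obtain a closed form $\omega_T$ on $X_T$. Its cohomology class is independent of $T$, and $\|\omega_T^-\|_{L^2}\to0$ as $T\to\infty$.

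We write the equations as
\[D_A\Phi=0,\qquad iF_A^+=q(\Phi)+\mu,\]
where $F_A$ is the curvature of the determinant line bundle, $q$ is the usual quadratic map, and $\mu$ is a real self-dual form. The number
\[\lambda=\int_{X_T}iF_A\wedge\omega_T\]
depends neither on $A$ nor on $T$. Choose $\mu$ with support in the interior of $\Om$ such that $\int\mu\wedge\omega\ne\lambda$. We can take $\mu$ as small as we like.

Suppose there are solutions for arbitrarily large $T$. The Weitzenb\"ock formula gives
\[\Delta|\Phi|^2\ge\Big(\frac s2-c_1|\mu|\Big)|\Phi|^2+c_2|\Phi|^4\]
with universal constants $c_1,c_2>0$. Hence $|\Phi|^2\le C$ with $C$ independent of $T$. If $\mu$ is small then $\Delta|\Phi|^2\ge\kappa^2|\Phi|^2$ over $\Om\cup[0,T]\times Y$ for some fixed $\kappa>0$. Setting $r=0$ on $\Om$, the maximum principle gives
\[|\Phi|^2\le C\,\frac{\cosh\kappa r}{\cosh\kappa T}\]
in this region.

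It follows that $\|F_A^+\|_{L^2}$ is bounded independently of $T$. So is $\|F_A^-\|_{L^2}$, by the Chern--Weil formula. Moreover, $\Phi$ tends uniformly to zero on the support of $\omega_T$, and $\omega_T$ is bounded in $L^1$. Therefore
\[\lambda=\int(q(\Phi)+\mu)\wedge\omega_T^++\int iF_A^-\wedge\omega_T^-
\longrightarrow\int\mu\wedge\omega,\]
contrary to the choice of $\mu$.
\end{proof}

\subsection{Gluing formulae}

Let $X$ be a closed $4$--manifold with $b^+\ge2$. For $z\in H_2(X;\R)$ and $\alpha\in\Lambda^*(H_1(X)/\text{torsion})$ set
\[m(X,z,\alpha)=\sum_{\mathfrak s}\operatorname{SW}(X,\mathfrak s)(\alpha)\,
e^{\langle c_1(\mathfrak s),z\rangle},\]
where the appropriate power of the $2$--dimensional class $U$ is inserted in each term. We suppress homology orientations, so identities between these numbers hold up to an overall sign. We need three standard facts from monopole Floer theory, see Sections~3, 36 and~39 of Kronheimer--Mrowka \cite{KM}.

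\begin{enumerate}
\item[(F1)] A compact $4$--manifold $A$ with connected boundary $Y$, together with a class $\alpha\in\Lambda^*H_1(A)$, has a relative invariant $x(A,\alpha)\in\widehat{HM}_\bullet(Y)$, defined as a sum over the $\spc$ structures on $A$. Suppose $X=A\cup_YB$ with $b^+(B)\ge2$, and that $z$ and $\beta$ are represented in the interior of $B$. Then $m(X,z,\alpha\wedge\beta)$ is the value on $x(A,\alpha)$ of a linear functional which depends only on $B$, $z$ and $\beta$.

\item[(F2)] If $\gamma$ is the core of $S^1\times D^3$ then $x(D^2\times S^2,1)=\pm x(S^1\times D^3,\gamma)$. Both classes generate the second highest non-zero group of $\widehat{HM}_\bullet(S^1\times S^2)$.

\item[(F3)] Let $Y$ be a rational homology sphere with positive scalar curvature and $A$ a rational homology ball bounded by $Y$. A $\spc$ structure on $A$ which restricts to $\mathfrak t$ contributes to $x(A,1)$ the reducible generator $e_{\mathfrak t}$, with its complex orientation, in the degree of $1\in\widehat{HM}_\bullet(S^3)$. Thus
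\[x(A,1)=\sum_{\mathfrak t}n_A(\mathfrak t)\,e_{\mathfrak t},\]
where $n_A(\mathfrak t)$ is the number of extensions of $\mathfrak t$ over $A$.
\end{enumerate}

Let $\gamma_1,\dots,\gamma_k$ be disjoint loops representing a basis for $H_1(X)/\text{torsion}$, and let $X^*$ be obtained by surgery on these loops. If $z$ is represented in their complement then (F1) and (F2), applied to one loop at a time, give
\begin{equation}\label{surgery}
m(X^*,z,1)=\pm m(X,z,\gamma_1\wedge\cdots\wedge\gamma_k).
\end{equation}
Up to sign, the right hand side does not depend on the basis.

\subsection{h-cobordisms}

Let $W$ be an h-cobordism between closed, simply connected $4$--manifolds $X_0,X_1$. We say $W$ is \emph{supported} in a compact set $K\subset X_0$ if the complement in $W$ of some compact set is a smooth product $[0,1]\times(X_0\setminus K)$.

The next proposition expresses the principle that a change of Seiberg--Witten invariants across $W$ must be carried by reduced Floer homology. For the boundaries of particular supports this goes back to Morgan--Szab\'o \cite{MS}, see also Ladu \cite{La}. Related non-vanishing results for the end Floer homology of exotic $\R^4$'s are due to Gadgil \cite{Ga} and Eli--Hom--Lidman \cite{EHL}. We need a version that puts no condition on the homology of the domain.

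\begin{prop}\label{prop:hcob}
Suppose $b^+(X_0)\ge2$ and that $W$ is supported in $K\subset R\subset X_0$, where $R$ is open and homeomorphic to $\R^4$. If $K$ lies in the interior of a connected domain $\Om\subset R$ whose boundary admits positive scalar curvature, then
\[m(X_0,z,1)=\pm m(X_1,z,1)\]
for all $z\in H_2(X_0;\R)=H_2(X_1;\R)$.
\end{prop}

\begin{proof}
Add to $\Om$ the relatively compact components of $R\setminus\Om$. Since $R$ is simply connected and has one end, $Y=\partial\Om$ is then connected.

Set $B=X_0\setminus\operatorname{int}\Om$ and $A_0=\Om$. The product structure gives a decomposition $X_1=A_1\cup_YB$. By excision, the part of $W$ between $A_0$ and $A_1$ is a homology cobordism relative to $Y$. It provides an isomorphism $H_1(A_0)\cong H_1(A_1)$ compatible with the maps from $H_1(Y)$. Every class in $H^2(X_0)$ vanishes on $R$, so by duality all of $H_2(X_0)$ is represented in the interior of $B$.

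By the classification of closed orientable $3$--manifolds of positive scalar curvature \cite{GL,Pe},
\[Y\cong Y'\,\#\,k(S^1\times S^2),\]
where $Y'$ is a connected sum of spherical space forms. Choose a non-separating sphere in each of the $k$ summands, and let $X_i'$ be the result of surgery on these spheres in $X_i$. Then
\[X_i'=A_i'\cup_{Y'}B',\]
where $A_i'$ and $B'$ are obtained from $A_i$ and $B$ by attaching $3$--handles along the spheres. The spheres lie in $R$, so they are null-homologous in $X_0$, hence also in $X_1$. Therefore $H_1(X_i')\cong\Z^k$, and $X_i$ is recovered from $X_i'$ by surgery on loops representing a basis.

Since $Y'$ is a rational homology sphere,
\[H_1(X_i')=\big(H_1(A_i')/\text{torsion}\big)\oplus\big(H_1(B')/\text{torsion}\big).\]
Choose loops in $B'$ representing a basis for the second summand. Choose loops in $A_0'$ and $A_1'$ representing bases for the first summand, in such a way that their classes correspond under $H_1(A_0')\cong H_1(A_1')$. Surgery on all these loops yields
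\[X_i''=A_i''\cup_{Y'}B''.\]
Applying \eqref{surgery} twice to $X_i'$ we find that
\begin{equation}\label{twice}
m(X_i,z,1)=\pm m(X_i'',z,1).
\end{equation}

The manifolds $X_i''$ and $X_i$ have the same Euler characteristic, and both have $b_1=0$. Hence they have the same $b_2$. The intersection form of $X_i$ is non-degenerate and is carried by cycles in $B''$, so $b_2(A_i'')=0$. Thus $A_0''$ and $A_1''$ are rational homology balls.

By the choice of loops there is an isomorphism $H_1(A_0'')\cong H_1(A_1'')$ compatible with the maps from $H_1(Y')$. As $H^2(A_i'')=\operatorname{Hom}(H_1(A_i''),\Q/\Z)$, the two restriction maps $H^2(A_i'')\to H^2(Y')$ have the same image and kernels of the same order. Furthermore, a $\spc$ structure on $W$ induces $\spc$ structures on $X_0$ and $X_1$ which agree over $B$. These extend across all the surgeries, so some $\spc$ structure on $Y'$ extends over both $A_0''$ and $A_1''$.

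It follows that $n_{A_0''}=n_{A_1''}$. By (F3), $x(A_0'',1)=x(A_1'',1)$, and the proposition follows from (F1) and \eqref{twice}.
\end{proof}

\section{Proof of Theorems~\ref{thm:small} and \ref{thm:bplus}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By Wall \cite{Wa} there is an h-cobordism $W$ between
\[X_0=K3\,\#\,\overline{\CP}{}^2\qquad\text{and}\qquad
X_1=3\CP^2\,\#\,20\overline{\CP}{}^2.\]
The function $m(X_0,\cdot,1)$ is non-zero, whereas $m(X_1,\cdot,1)=0$. By the theorem of Casson, Freedman and De~Michelis--Freedman (see \cite{DF} and \cite[Theorem~9.3.1]{GS}), $W$ is supported in a compact subset $K$ of an open set $R\subset X_0$ which is homeomorphic to $\R^4$ and diffeomorphic to an open subset of $\R^4$. After enlarging $K$ we may assume it is a connected domain. Proposition~\ref{prop:hcob} now gives:
\begin{enumerate}
\item[($*$)] $K$ does not lie in the interior of a domain in $R$ whose boundary admits positive scalar curvature.
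\end{enumerate}
Part~(i) follows from ($*$), Theorem~\ref{thm:cut} and Proposition~\ref{prop:examples}.

Part~(ii) uses Gromov's band argument \cite{Gr}. Suppose $d>\pi/2$, and choose $\lambda<1$ such that $\ell=\pi/(4\lambda)$ satisfies $2\ell<d$. By smoothing the distance from $K$ we obtain a compact band in $U\setminus K$, separating $K$ from infinity, and a smooth function $\rho$ from the band to $[-\ell,\ell]$ with $|\nabla\rho|\le1$. We can arrange that $\pm\ell$ are regular values whose preimages are the outer and inner boundaries, respectively. Set
\[h=3\lambda\tan(2\lambda\rho).\]
Then both boundaries are barriers, and
\[s+\frac43h^2-2|\nabla h|\ge12(1-\lambda^2)>0.\]
Minimize $\mathcal A$, with the integral of $h$ taken relative to a fixed reference domain. The minimizer contains $K$ in its interior, and by \eqref{stab} its boundary admits positive scalar curvature. This contradicts ($*$).
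\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Let $V\subset\R^4$ be connected and open. Form $V\#R$ at a point in the unbounded component of $R\setminus K$. This is an open subset of $S^4\#R\cong R$ containing $K$. Remove a properly embedded line which avoids $K$ and runs from infinity in $V$, once through the neck, to infinity in $R$. The result $U$ is an end sum of $V$ and $R$, so it is homeomorphic to $V$ (see \cite[Section~9.4]{GS}). Now apply Theorem~\ref{thm:small}~(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bplus}]
Suppose $M$ contains a closed surface of positive self-intersection. By Proposition~\ref{prop:examples} and Theorem~\ref{thm:cut} this surface lies in a domain $\Om$ with a metric of positive scalar curvature which is a product near the boundary. Embed $\Om$ in $X$. Since $b^+(\Om)>0$, Proposition~\ref{prop:vanish} applies to every $\spc$ structure on $X$. As $b^+(X)\ge2$, all Seiberg--Witten invariants of $X$ vanish, contrary to assumption.
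\end{proof}

\end{document}
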